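# Transcendental Kuranishi spaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The deformation space of a compact complex manifold can be transcendental. This may mean that the space has a transcendental number as a constant modulus, or that it is not algebraic at all. We show that both things happen.

Let $M$ be a compact complex manifold, and let $K(M)$ be its Kuranishi space, the base of its miniversal deformation. It is a germ of a complex space, possibly non-reduced. Two germs are *smoothly equivalent* if they become isomorphic after multiplication by smooth germs. We call a germ *exponential* if its local ring is isomorphic to
$$\mathbb C\{z_1-a_1,\dots ,z_n-a_n\}/(F_1,\dots ,F_r),\qquad F_k=P_k(z_1,\dots ,z_n,e^{2\pi iz_1},\dots ,e^{2\pi iz_n}),\tag{1}$$
where the $P_k$ are polynomials with algebraic coefficients and $a\in\mathbb C^n$ is any common zero of the $F_k$. Here are three examples (for the first, see Section 4):
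$$\begin{aligned}
\Sigma_1:&\quad xy(y-x)(y-\pi x)=0&&\text{at }(0,0);\\
\Sigma_2:&\quad xy(y-x)(y-zx)(y-e^{2\pi iz}x)=0&&\text{at }(0,0,\tfrac12);\\
\Sigma_3:&\quad y^2=x^3&&\text{at }(0,0).
\end{aligned}$$

Vakil [V] proved that every singularity of finite type over $\mathbb Z$ occurs, up to smooth equivalence, on the deformation space of a smooth projective surface. In Section 1 of [V] he points out that $\Sigma_1$ is not of this kind. He asks whether it occurs for a compact complex manifold, and whether it occurs for a projective one, and he expects negative answers. He also asks for any natural object whose deformation space is not equivalent to one of finite type over $\mathbb Z$. We know of no earlier example among compact complex manifolds. The singular Kuranishi spaces of non-Kähler manifolds found by Ghys [G] and Rollenske [R], for instance, have polynomial equations.

Our main result is the following.

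**Theorem 1.1.** *Every exponential germ is isomorphic to the Kuranishi space of a compact connected complex manifold whose Kuranishi family is universal.*

No smooth factor is needed, and nilpotents are included.

**Corollary 1.2.** (a) *There is a compact complex manifold with Kuranishi space $\Sigma_1$. No projective manifold has a Kuranishi space smoothly equivalent to $\Sigma_1$.*

(b) *There is a compact complex manifold whose Kuranishi space is not smoothly equivalent to any germ of a scheme of finite type over $\mathbb C$.*

(c) *There is a compact complex manifold which has non-trivial one-parameter deformations, all of them with zero Kodaira–Spencer class.*

Part (a) answers both of Vakil's questions on manifolds, the first one contrary to his expectation. Our manifolds have large dimension and are not Kähler. We do not settle the Kähler case.

The method has a parallel in the work of Fialowski and Fuchs [FF] on the Lie algebra $L_1$ of vector fields with a double zero. They found a cuspidal branch in its miniversal base; in their terminology, all the non-trivial deformations in (c) are *singular*. They realize the deformations as motions of $L_1$ inside a larger algebra of vector fields, and they enlarge the coefficient module until the cocycles become coboundaries. The obstructions then reduce to a few explicit numerical conditions.

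Our argument has a similar outline. Enlarging the module of vector fields gives all deformations of an ambient manifold. Deformations of the final manifold are then identified with motions of a configuration inside the ambient one, and the obstructions become finitely many incidence conditions. These can be written in closed form, which matters here because every finite jet of a germ is algebraic.

The ambient manifolds are those of López de Medrano and Verjovsky [LV]. Encoding equations by incidences goes back to von Staudt and Mnëv [Mn], and recording incidences by blow-ups is a step in [V]. The new ingredient is a nodal rational curve. Together with some smooth rational curves, it makes the moduli $\lambda_j$ of the ambient manifold *and* their exponentials $e^{2\pi i\lambda_j}$ appear as projective invariants in a single tangent space.

Sections 2 and 3 collect known material on deformations and on the ambient manifolds. Section 4 treats the three germs and deduces Corollary 1.2. Section 5 constructs the curves, and Section 6 proves Theorem 1.1.

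## 2. Deformations and blow-ups

Throughout, $A$ is a local Artin $\mathbb C$-algebra with maximal ideal $\mathfrak m$. For a germ $\Sigma$ we write $\Sigma(A)$ for the set of morphisms $\operatorname{Spec}A\to\Sigma$. The set of isomorphism classes of deformations of $M$ over $A$ is $\operatorname{Def}_M(A)$.

If $\mathcal M$ is a deformation of $M$, a deformation of a closed submanifold $Z\subset M$ *in* $\mathcal M$ is a closed subspace of $\mathcal M$, flat over the base, with special fibre $Z$. Thus a deformation of a point is a section. We write $\Theta_M$ for the sheaf of holomorphic vector fields, and $\Theta_{M,Z}$ for the subsheaf of fields tangent to $Z$.

We use four standard facts.

* **(D1)** Every deformation of $M$ over a germ is induced from the Kuranishi family, whose Kodaira–Spencer map is bijective ([K], [D]).
* **(D2)** Suppose that $H^0(\Theta_M)=0$ and that a deformation over a smooth germ $\Lambda$ has bijective Kodaira–Spencer map. Then $\Lambda(A)\to\operatorname{Def}_M(A)$ is bijective, and deformations over $A$ have no non-trivial automorphisms [Sc].
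* **(D3)** If the normal bundle of $Z$ has no non-zero sections, then $Z$ has at most one deformation in a given $\mathcal M$ over $A$.
* **(D4)** Let $\mathcal D\subset\mathcal M$ be a deformation over $A$ of a smooth divisor $D$. If $H^0(Z,\mathcal O(D)|_Z)=0$, then every deformation $\mathcal Z$ of $Z$ in $\mathcal M$ lies in $\mathcal D$.

The last two follow by induction on the length of $A$. In (D4), the induction shows that $H^0(\mathcal Z,\mathcal O(\mathcal D)|_{\mathcal Z})=0$.

**Lemma 2.1.** *If a deformation of $M$ over a germ $\Sigma$ gives bijections $\Sigma(A)\to\operatorname{Def}_M(A)$ for all $A$, then it is the Kuranishi family of $M$, and it is universal.*

*Proof.* By (D1) the deformation is induced by a morphism $g:\Sigma\to K=K(M)$. The maps $K(A)\to\operatorname{Def}_M(A)=\Sigma(A)$ define a homomorphism $h:\widehat{\mathcal O}_\Sigma\to\widehat{\mathcal O}_K$ with $g^*h=\mathrm{id}$, so $h$ is injective. It is bijective on cotangent spaces, so it is surjective. Thus $g$ is an isomorphism on completions, and hence an isomorphism. Classifying maps are unique because they are determined by their restrictions to Artin subspaces. ∎

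The next lemma is well known; compare [H].

**Lemma 2.2.** (a) *Let $Z\subset M$ be a closed submanifold whose components have codimension at least $2$. Blowing up is an equivalence between deformations of the pair $(M,Z)$ over $A$ and deformations of $\operatorname{Bl}_ZM$ over $A$.*

(b) *Let $R$ be a compact connected manifold with $H^0(\Theta_R)=H^1(\Theta_R)=H^1(\mathcal O_R)=0$. Then $\mathcal M\mapsto\mathcal M\times R$ is an equivalence between deformations of $M$ and of $M\times R$ over $A$.*

*Proof.* (a) Let $\beta:\widetilde M\to M$ be the blow-up. The cokernel of $\Theta_{\widetilde M}\to\beta^*\Theta_M$ is the universal quotient bundle on the exceptional divisor, and its direct image is the normal bundle of $Z$. Hence $\beta_*\Theta_{\widetilde M}=\Theta_{M,Z}$ and $R^1\beta_*\Theta_{\widetilde M}=0$.

Cover $M$ by Stein open sets $V$. Deformations of the pair are trivial over each $V$, and deformations of $\widetilde M$ are trivial over each $\beta^{-1}V$. Over any open set $V'\subset M$, the two trivial deformations have the same automorphism group $\exp(H^0(V',\Theta_{M,Z})\otimes\mathfrak m)$. So the gluing data, and their isomorphisms, are the same on both sides.

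(b) For the projection $\beta:M\times R\to M$, the Künneth formula gives $\beta_*\Theta_{M\times R}=\Theta_M$ and $R^1\beta_*\Theta_{M\times R}=0$. The same argument applies. ∎

## 3. Cohomology of $Y_\lambda$

The manifolds of this section and their deformations are studied in [LV] and [Me]. We give proofs for the case we need.

Let $N$ be a finite set divided into three *blocks* $B_0,B_1,B_2$, each with at least six elements. Fix two elements, named $0\in B_0$ and $1\in B_1$, and put $N'=N\setminus\{0,1\}$. Let $\Lambda$ be the set of $\lambda\in\mathbb C^N$ such that

* the $\lambda_j$ are pairwise distinct, with $\lambda_0=0$ and $\lambda_1=1$;
* $\lambda_j$ is at distance less than $1/10$ from $0$, $1$ or $i$, according as $j$ lies in $B_0$, $B_1$ or $B_2$.

Let $U\subset\mathbb P(\mathbb C^N)$ be the set of points with a non-zero coordinate in each block. For $\lambda\in\Lambda$, let $\mathbb C$ act on $U$ by
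$$s\cdot x=(e^{2\pi is\lambda_j}x_j)_{j\in N}.$$

**Lemma 3.1.** *The quotients $Y_\lambda=U/\mathbb C$ form a holomorphic family $\mathcal Y\to\Lambda$ of compact manifolds, and $\rho:U\times\Lambda\to\mathcal Y$ is a principal $\mathbb C$-bundle.*

*Proof.* Define $h:U\to\mathbb R^2$ by $h_k(x)=\log\|x_{B_k}\|-\log\|x_{B_0}\|$, $k=1,2$. The differential of $s\mapsto h(s\cdot x)$ is
$$\dot s\mapsto\bigl(\operatorname{Re}2\pi i\dot s(m_1-m_0),\ \operatorname{Re}2\pi i\dot s(m_2-m_0)\bigr),$$
where $m_k$ is a weighted mean of the $\lambda_j$, $j\in B_k$. It differs from the similarity $\dot s\mapsto-2\pi(\operatorname{Im}\dot s,\operatorname{Re}\dot s)$ by an operator of norm at most $2\pi\sqrt2/5$. By the contraction principle, $s\mapsto h(s\cdot x)$ is a diffeomorphism $\mathbb C\to\mathbb R^2$.

Hence the action gives a diffeomorphism $\mathbb C\times h^{-1}(0)\times\Lambda\to U\times\Lambda$, so it is free and proper. The set $h^{-1}(0)$ is compact. ∎

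Fix $\lambda^\circ\in\Lambda$ such that at least three of the numbers $\lambda_j^\circ$, $j\in B_2$, are purely imaginary. From now on $\Lambda$ denotes the germ at $\lambda^\circ$, and $Y=Y_{\lambda^\circ}$. Put $\mathbf 1=(1,\dots ,1)$ and $\mathfrak h=\mathbb C^N/\langle\mathbf 1,\lambda^\circ\rangle$. For $\mu\in\mathbb C^N$ let $\xi_\mu=2\pi i\sum\mu_jx_j\partial/\partial x_j$, and let $\xi=\xi_{\lambda^\circ}$.

**Lemma 3.2.** *The map $\mu\mapsto d\rho(\xi_\mu)$ identifies $\mathfrak h$ with $H^0(\Theta_Y)$. The Kodaira–Spencer map of $\mathcal Y\to\Lambda$ is bijective.*

*Proof.* Embed $\Theta_Y$ in the larger module $\mathcal F=\rho_*\rho^*\Theta_Y$. Differentiation along the fibres of $\rho$ gives an exact sequence
$$0\to\Theta_Y\to\mathcal F\xrightarrow{\ \partial\ }\mathcal F\to0 .$$
Under the identification $\rho^*\Theta_Y=\Theta_U/\mathcal O_U\xi$, the operator $\partial$ is induced by $\operatorname{ad}\xi$.

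By Scheja's theorem [Sj], removing an analytic set of codimension $c$ from a manifold does not change the cohomology of a vector bundle in degrees $\le c-2$. The complement of $U$ has codimension at least $6$. Therefore
$$H^0(\mathcal O_U)=\mathbb C,\qquad H^0(\Theta_U)=\mathfrak{pgl}(\mathbb C^N),\qquad H^1(\mathcal O_U)=H^2(\mathcal O_U)=H^1(\Theta_U)=0.$$
It follows that $H^0(\mathcal F)=\mathfrak{pgl}(\mathbb C^N)/\mathbb C\xi$ and that $H^1(\mathcal F)\subset H^1(U,\rho^*\Theta_Y)=0$.

So $H^0(\Theta_Y)$ and $H^1(\Theta_Y)$ are the kernel and the cokernel of $\operatorname{ad}\xi$ on $\mathfrak{pgl}(\mathbb C^N)/\mathbb C\xi$. The off-diagonal fields have the non-zero weights $2\pi i(\lambda^\circ_j-\lambda^\circ_k)$. Hence both spaces are isomorphic to $\mathfrak h$, which has dimension $\dim\Lambda$.

It remains to prove that the Kodaira–Spencer map is injective. Suppose that the first-order deformation $\lambda^\circ+t\mu$, with $t^2=0$ and $\mu_0=\mu_1=0$, is trivial. After a trivialization, the quotient map becomes a first-order deformation of $\rho:U\to Y$, that is, an element $\eta\in H^0(\mathcal F)$. This map is constant along $\xi+t\xi_\mu$, so $\partial\eta+d\rho(\xi_\mu)=0$. Thus $\mu$ vanishes in the cokernel $\mathfrak h$, and $\mu_0=\mu_1=0$ gives $\mu=0$. ∎

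Let $\mathcal X\to\Lambda$ be the blow-up of $\mathcal Y$ along the section $p=\rho(\mathbf 1)$, and let $X$ be its special fibre. For $\lambda\in\Lambda(A)$, write $\mathcal X_\lambda$ for the induced deformation.

**Theorem 3.3.** *Every deformation of $X$ over $A$ is isomorphic to $\mathcal X_\lambda$ for a unique $\lambda\in\Lambda(A)$, by a unique isomorphism.*

*Proof.* By Lemma 3.2, the evaluation map $H^0(\Theta_Y)\to T_pY=\mathfrak h$ is bijective. Hence $H^0(\Theta_{Y,p})=0$ and $H^1(\Theta_{Y,p})=H^1(\Theta_Y)$. By Lemmas 2.2(a) and 3.2, the family $\mathcal X$ satisfies the hypotheses of (D2). ∎

The exceptional divisor $\mathcal E\subset\mathcal X$ has fibres $\mathbb P(\mathbb C^N/\langle\mathbf 1,\lambda\rangle)$. We identify it with $\mathbb P(\mathbb C^{N'})\times\Lambda$ by the coordinates
$$y_j(x)=x_j-x_0-\lambda_j(x_1-x_0),\qquad j\in N'.\tag{2}$$
Its special fibre is denoted by $E$.

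## 4. The three germs

**Theorem 4.1.** *The germs $\Sigma_1,\Sigma_2,\Sigma_3$ are exponential. The first is not smoothly equivalent to the Kuranishi space of a projective manifold. The second is not smoothly equivalent to an algebraic germ. Every holomorphic arc in the third has zero derivative at the origin.*

*Proof.* The germs $\Sigma_2$ and $\Sigma_3$ are exponential by definition. Put $f_\alpha=xy(y-x)(y-\alpha x)$. The Jacobian ideal $J$ of $f_\pi$ is generated by two coprime cubic forms, so $(x,y)^5=(x,y)^2J$. By the finite determinacy theorem [GLS, Theorem I.2.23], every function congruent to $f_\pi$ modulo $(x,y)^5$ becomes $f_\pi$ after a change of coordinates. This applies to
$$xy(y-x)\Bigl(y-\frac{e^{2\pi ix}-1}{2i}\Bigr),$$
so $\Sigma_1$ is exponential.

Next, suppose that $M$ is projective and that $K=K(M)$ is smoothly equivalent to $\Sigma_1$. We use the familiar conjugation argument. Let $h$ be the point of $M$ in a Hilbert scheme $H$, and let $T$ be the smallest subvariety of $H\times\mathbb A^1$ that is defined over $\overline{\mathbb Q}$ and contains $(h,\pi)$. Since $\pi$ is transcendental, the second coordinate is not constant on $T$.

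The points of $T(\mathbb C)$ that lie on no proper $\overline{\mathbb Q}$-subvariety are conjugate to $(h,\pi)$ under $\operatorname{Aut}(\mathbb C/\overline{\mathbb Q})$. By Baire's theorem, there are therefore automorphisms $\sigma$ with $(\sigma h,\sigma\pi)$ arbitrarily close to $(h,\pi)$ and $\sigma\pi\ne\pi$. The conjugate manifold $M^\sigma$ is then the fibre of the Kuranishi family at a point $\kappa$ near the origin.

Versality is an open property [B]. Hence $K(M^\sigma)$ is smoothly equivalent to $(K,\kappa)$, which is either smooth or smoothly equivalent to $\Sigma_1$. On the other hand, algebraic and analytic deformations of a projective manifold over Artin rings agree by GAGA. So the completion of $K(M^\sigma)$ is the $\sigma$-conjugate of that of $K$, and up to smooth factors it is given by $f_{\sigma\pi}=0$. Comparing tangent cones, we find that $\sigma\pi$ is one of the six cross-ratios of $\infty,0,1,\pi$. This is false when $\sigma\pi$ is close enough to $\pi$ and different from it.

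The germ $\Sigma_2$ is a version of an example of Whitney [W]. Suppose that $\Sigma_2\times(\mathbb C^k,0)$ is a germ of a scheme $T$ of finite type. Its singular locus $\{x=y=0\}$ is then an open piece of an irreducible algebraic variety $D\subset T$. Let $\Gamma$ be the set of $(d,\alpha,\beta)\in D\times\mathbb C^2$ such that $0,1,\alpha,\beta$ are distinct and $\mathcal O_{T,d}/\mathfrak m_d^6$ is isomorphic to the corresponding truncation at the vertex of the cone
$$\{xy(y-x)(y-\alpha x)(y-\beta x)=0\}\subset\mathbb C^{k+3}.$$
The set $\Gamma$ is constructible and has finite fibres over $D$, so $\dim\Gamma\le\dim D$.

The local analytic section $d\mapsto(d,z(d),e^{2\pi iz(d)})$ lies in $\Gamma$. Its image therefore contains an open subset of an irreducible component of $\overline\Gamma$. On this subset the projection to $\mathbb C^2$ has rank one, so the component projects into an algebraic curve. This contradicts the algebraic independence of $z$ and $e^{2\pi iz}$.

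Finally, if $y(t)^2=x(t)^3$ and $x(0)=0$, then $x$ and $y$ vanish to order at least $2$ and $3$ respectively. ∎

Corollary 1.2 follows from Theorems 1.1 and 4.1. In part (c), the arc $(t^2,t^3)$ gives a non-trivial deformation because the Kuranishi family is universal.

## 5. Some special curves on $X$

For $I\subset N$ let $\varepsilon_I\in\mathbb C^N$ be its characteristic vector, and write $\varepsilon_j=\varepsilon_{\{j\}}$. Call $I$ *admissible* if both $I$ and $N\setminus I$ have at least two elements in each block. Put
$$w=(w_j)_{j\in N},\qquad w_j=e^{2\pi i\lambda_j}.$$
Then $w_0=w_1=1$, and $w_j\neq1$ for $j\in N'$. Within each block the $w_j$ are pairwise distinct. Also $w=1\cdot\mathbf 1$, so $\rho(w)=p$.

For admissible $I$, let $\ell_I$ be the line through $\varepsilon_I$ and $\varepsilon_{N\setminus I}$. Let $\ell_*$ be the line through $\mathbf 1$ and $w$. All these lines contain $\mathbf 1$. They lie in $U$, because in each case the two spanning vectors are linearly independent on every block.

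**Lemma 5.1.** *At $\lambda=\lambda^\circ$, the map $\rho$ embeds $\ell_I$ in $Y$. It immerses $\ell_*$ and identifies only the two points $\mathbf 1$ and $w$. The two branches at $p$ have the distinct tangent directions*
$$[\,w_j-1\,]_{j\in N'}\qquad\text{and}\qquad[\,w_j^{-1}-1\,]_{j\in N'}.\tag{3}$$

*Proof.* Let $x=a\varepsilon_I+b\varepsilon_{N\setminus I}$, where by symmetry $a\ne0$. If $s\cdot x\in\ell_I$, then $s(\lambda_j-\lambda_k)\in\mathbb Z$ for all $j,k\in I$. The set $I$ meets all three blocks, so these $\lambda_j$ do not lie on a real line. Hence $s=0$. The field $\xi$ is not tangent to $\ell_I$ at $x$, because $\lambda$ is not constant on $I$. This proves the first statement.

Suppose that $\xi$ is tangent to $\ell_*$ at $a\mathbf 1+bw$. Then there are $a',b'$ with
$$\lambda_j(a+bw_j)=a'+b'w_j\qquad\text{for all }j.$$
The indices $0$ and $1$ give $a'+b'=0$ and $a+b=0$. So $b\neq0$ and $b\lambda_j=b'$ for all $j\in N'$, which is impossible. Thus $\rho|_{\ell_*}$ is an immersion.

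The point $w-\mathbf 1$ is the only point of $\ell_*$ with $x_0=0$, so it is identified with no other. The other points are $x(t)=(1-t)\mathbf 1+tw$, and they have $x_0=x_1=1$. If $s\cdot x(t)=x(t')$, these two coordinates show that $s\in\mathbb Z$ and that the Laurent polynomial
$$u^s(1-t+tu)-(1-t'+t'u)$$
vanishes at every $u=w_j$.

By the choice of $\lambda^\circ$, four distinct values $w_j$ are real and positive. The polynomial has at most four terms, so it is zero, by Descartes' rule applied to its real and imaginary parts. This leaves only $s=0$ with $t=t'$, or $(s,t,t')=(1,0,1)$, or $(s,t,t')=(-1,1,0)$.

The branch through $\mathbf 1$ has direction $[y(w)]$. The action of $-1$ carries the other branch to the line through $\mathbf 1$ and $(w_j^{-1})$. Formula (2) now gives (3). The two directions differ because $(w_j-1)/(w_j^{-1}-1)=-w_j$ is not constant. ∎

Thus the lines lift to embedded rational curves $C_I$ and $C_*$ in $X$, transversal to $E$. Letting $\lambda$ vary, we obtain families $\mathcal C_I,\mathcal C_*\subset\mathcal X$ over $\Lambda$. The curve $\mathcal C_I$ meets $\mathcal E$ in the section $[y(\varepsilon_I)]$, and $\mathcal C_*$ meets it in the two sections (3).

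If $I\ne N$ has at least two elements in each block, put
$$U_I=U\cap\mathbb P(\mathbb C^I),\qquad\mathcal Y_I=\rho(U_I\times\Lambda).$$
This family of submanifolds misses $p$, so we regard it as lying in $\mathcal X$. Its special fibre is $Y_I$.

**Definition.** A *configuration* in $X$ consists of a finite list of points $p_a$, a finite list of connected closed submanifolds $Z_b$, and a set of pairs $(a,b)$, called *incidences*, for which $p_a\in Z_b$. Repetitions are allowed, and we may have $p_a\in Z_b$ without $(a,b)$ being an incidence.

A *deformation* of the configuration consists of a deformation of $X$ and deformations $\mathbf p_a,\mathcal Z_b$ in it, with $\mathbf p_a\subset\mathcal Z_b$ for every incidence.

A deformation of a configuration in $\mathcal X\to\Lambda$ is *forced* if, for every $A$ and every $\lambda\in\Lambda(A)$, its pullback is the only deformation of the configuration in $\mathcal X_\lambda$. Its members are then also called forced.

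Concatenating lists shows that finitely many forced members always belong to one forced configuration.

**Lemma 5.2.** (a) *The families $\mathcal E$ and $\mathcal Y_I$ are forced.*

(b) *A section of $\mathcal X$ is forced if it lies on two forced families of submanifolds whose special fibres meet, near the section, in one reduced point.*

(c) *If two or more forced sections of $\mathcal E$ are linearly independent at $\lambda^\circ$, then their linear span is forced.*

*Proof.* (a) We apply (D3). The normal bundle of $E$ is $\mathcal O(-1)$. A section of the normal bundle of $Y_I$ is a $\mathbb C$-invariant section of $\mathcal O(1)\otimes\mathbb C^{N\setminus I}$ on $U_I$. By Hartogs' theorem it is a linear map $\mathbb C^I\to\mathbb C^{N\setminus I}$ commuting with $\operatorname{diag}(\lambda^\circ)$. Such a map is zero, since the $\lambda_j^\circ$ are distinct.

(b) Add the point and its two incidences. Over $A$, the local ring of the intersection of the two families is a quotient of $A$, by Nakayama's lemma. So the intersection contains at most one section through the given point.

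(c) Add the span, with an incidence for each of the given points. By (D4), any deformation of the span lies in $\mathcal E$. It is therefore a family of linear subspaces, and it is determined by the independent sections which it contains. ∎

**Lemma 5.3.** *The curves $\mathcal C_I$, for $I$ admissible, and the curve $\mathcal C_*$ are forced.*

*Proof.* The curve $\mathcal C_I$ meets $\mathcal Y_I$ and $\mathcal Y_{N\setminus I}$ in the sections $\rho(\varepsilon_I)$ and $\rho(\varepsilon_{N\setminus I})$. The curve $\mathcal C_*$ meets $\mathcal Y_{N'}$ in the section $\rho(w-\mathbf 1)$. On the special fibre each of these intersections is a reduced point.

In each case, take the configuration formed by the curve, the submanifolds just named and the intersection points. Declare each point incident to the curve and to its submanifold. By Lemma 5.2(a) and the proof of Lemma 5.2(b), it suffices to show that the deformation of the curve is unique.

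Let $\lambda\in\Lambda(A)$, and let $\mathcal C\subset\mathcal X_\lambda$ be the curve in a deformation of this configuration. Then $\mathcal C\cong\mathbb P^1_A$. By transversality, $\mathcal C\cap\mathcal E$ consists of a section $\sigma_0$ through the point corresponding to $\mathbf 1$ and, for $C_*$, a second section $\sigma_1$. The blow-down $f:\mathcal C\to\mathcal Y_\lambda$ sends these sections to $p$.

Since $H^1(\mathcal O_{\mathcal C})=0$, the principal $\mathbb C$-bundle $\rho$ becomes trivial on $\mathcal C$. Hence $f$ has a unique lift $\tilde f:\mathcal C\to U\times\operatorname{Spec}A$ with $\tilde f(\sigma_0)=\mathbf 1$. On the special fibre this lift is the inclusion of the original line. So $\tilde f$ is an isomorphism onto $\mathbb P(L)$, where $L\subset A^N$ is a direct summand of rank two containing $\mathbf 1$.

For $C_I$, the incidences give vectors $x'\in L\cap A^I$ and $x''\in L\cap A^{N\setminus I}$ reducing to $\varepsilon_I$ and $\varepsilon_{N\setminus I}$. They form a basis of $L$. Writing $\mathbf 1=ax'+bx''$, we get $ax'=\varepsilon_I$ and $bx''=\varepsilon_{N\setminus I}$. Thus $\mathbb P(L)=\ell_I$.

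For $C_*$, we have $\tilde f(\sigma_1)=s\cdot\mathbf 1$ with $s\in1+\mathfrak m$. So $L$ has the basis $\mathbf 1,\ (e^{2\pi is\lambda_j})_j$. The incidences give a vector $a\mathbf 1+b(e^{2\pi is\lambda_j})_j$, with $b$ a unit, whose coordinates $0$ and $1$ vanish:
$$a+b=0,\qquad a+be^{2\pi is}=0.$$
Hence $e^{2\pi is}=1$. Since $s-1$ is nilpotent, $s=1$. Thus $\mathbb P(L)=\ell_*$.

In both cases $f$ is determined up to reparametrization. The subspace $f^{-1}(p)$ is a Cartier divisor, so $f$ has a unique lift to the blow-up. This determines $\mathcal C$. ∎

By Lemma 5.2(b), the sections $[y(\varepsilon_I)]$ and the sections (3) are forced. We now use them to do arithmetic in $\mathcal E$.

**Lemma 5.4.** *For distinct $j,k\in N'$, the constant sections $[\varepsilon_j]$ and $[\varepsilon_j+\varepsilon_k]$ of $\mathcal E$ are forced.*

*Proof.* Let $J=\{j\}$ or $J=\{j,k\}$. Choose two different sets $I,I'\subset N'\setminus J$, each with exactly two elements in every block. The sets $I$, $I'$, $I\cup J$ and $I'\cup J$ are admissible. By (2), the corresponding forced sections are $[\varepsilon_I]$, $[\varepsilon_{I'}]$, $[\varepsilon_{I\cup J}]$ and $[\varepsilon_{I'\cup J}]$. The line through the first and third meets the line through the second and fourth exactly in $[\varepsilon_J]$. Apply Lemma 5.2. ∎

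For $f\in\mathcal O_\Lambda$ and distinct $j,k\in N'$, put $Q_{jk}(f)=[\varepsilon_j-f\varepsilon_k]$. Call the function $f$ *forced* if $Q_{jk}(f)$ is forced for some pair $j,k$.

**Lemma 5.5.** *If $f$ is forced, then all the $Q_{jk}(f)$ are forced. The forced functions form a $\mathbb Q$-subalgebra of $\mathcal O_\Lambda$, and the inverse of a forced unit of $\mathcal O_\Lambda$ is forced. If $[y]$ is a forced section of $\mathcal E$ and $y_j$ is a unit, then every $y_k/y_j$ is forced.*

*Proof.* Let $j,k,l$ be distinct, and let angle brackets denote linear spans. We have
$$\begin{aligned}
Q_{jl}(fg)&=\langle Q_{jk}(f),Q_{kl}(g)\rangle\cap\langle\varepsilon_j,\varepsilon_l\rangle,\\
Q:=[\varepsilon_j-f\varepsilon_k-g\varepsilon_l]&=\langle Q_{jk}(f),\varepsilon_l\rangle\cap\langle Q_{jl}(g),\varepsilon_k\rangle,\\
Q_{jk}(f+g)&=\langle Q,Q_{kl}(1)\rangle\cap\langle\varepsilon_j,\varepsilon_k\rangle .
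\end{aligned}$$
For all values of $f$ and $g$, each span is generated by two distinct points, and the two lines in each row are distinct. So Lemma 5.2 applies.

By Lemma 5.4, all $Q_{jk}(-1)$ are forced, and the first row gives all $Q_{jl}(1)$. Multiplying by $1$ on either side changes either index of $Q_{jk}(f)$, which proves the first assertion. The three rows then give products and sums. For a unit $f$ we have $Q_{jk}(f)=Q_{kj}(1/f)$, which gives inverses, and hence all rational constants. Finally, for $k\neq j$,
$$Q_{jk}(-y_k/y_j)=\langle y,\ \varepsilon_l\ (l\ne j,k)\rangle\cap\langle\varepsilon_j,\varepsilon_k\rangle ,$$
and Lemma 5.2 applies again. ∎

The following lemma is the purpose of the construction.

**Lemma 5.6.** *For every $j\in N'$, the functions $\lambda_j$ and $w_j=e^{2\pi i\lambda_j}$ are forced.*

*Proof.* Take $k\in N'\setminus\{j\}$ in the block of $j$. Choose $I$ with exactly two elements in each block, containing $1$ and none of $0,j,k$. Both $I$ and $I\cup\{k\}$ are admissible. By (2), the ratios $y_k/y_j$ of the corresponding forced sections are $\lambda_k/\lambda_j$ and $(\lambda_k-1)/\lambda_j$. Their difference is $1/\lambda_j$, so $\lambda_j$ is forced.

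The two sections (3) give the forced functions
$$u=\frac{w_j-1}{w_k-1},\qquad v=\frac{w_j^{-1}-1}{w_k^{-1}-1}.$$
We have
$$1-u=\frac{w_k-w_j}{w_k-1},\qquad 1-v=\frac{w_k-w_j}{w_j(w_k-1)}.$$
Both are units, so $w_j=(1-u)/(1-v)$ is forced. ∎

**Corollary 5.7.** *Let $f_1,\dots ,f_r$ be polynomials with rational coefficients in the $\lambda_j$ and $e^{2\pi i\lambda_j}$, vanishing at $\lambda^\circ$. Let $\Sigma\subset\Lambda$ be the subspace they define. There is a configuration in $X$, with a deformation over $\Sigma$, whose deformations over any $A$ are classified up to isomorphism by $\Sigma(A)$.*

*Proof.* Fix distinct $j,k,l\in N'$. By Lemmas 5.5 and 5.6, there is a forced configuration containing all the points $Q_{jk}(f_\nu)$ and the line $\langle\varepsilon_j,\varepsilon_l\rangle$. At $\lambda^\circ$ these points lie on this line. Add the $r$ corresponding incidences.

By Theorem 3.3, deformations of the old configuration over $A$ are classified by $\lambda\in\Lambda(A)$. The new incidences hold exactly when $f_\nu(\lambda)=0$ in $A$ for all $\nu$. ∎

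## 6. Proof of Theorem 1.1

It remains to replace a configuration by a manifold. The members of a configuration may meet, or even coincide, in ways that deformations need not preserve. We therefore separate them before blowing up.

Let $S$ be the blow-up of $\mathbb P^2$ at four points in general position. A vector field on $\mathbb P^2$ is uniquely determined by its values at these points, and the values are arbitrary. Hence $H^0(\Theta_S)=H^1(\Theta_S)=0$. Also $H^1(\mathcal O_S)=0$, so every power $R=S^d$ satisfies the hypotheses of Lemma 2.2(b).

Let $D_1$ and $D_3$ be the exceptional curves over the first and second points. Let $D_2$ be the strict transform of the line through the first and second points, and $D_4$ that of the line through the second and third. These four $(-1)$-curves form a chain: consecutive ones meet transversally in one point, and the other pairs are disjoint.

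**Lemma 6.1.** *Let $R'=D_{c_1}\times\dots\times D_{c_d}\subset R$. Let $Z\subset X$ be a connected closed submanifold, possibly a point, and let $\mathcal X'$ be a deformation of $X$ over $A$. Then every deformation $\mathcal W$ of $Z\times R'$ in $\mathcal X'\times R$ equals $\mathcal Z\times R'$ for a unique deformation $\mathcal Z$ of $Z$ in $\mathcal X'$.*

*Proof.* Apply (D4) to the pullback of $D_{c_\nu}$ from each factor of $R$. This gives $\mathcal W\subset\mathcal X'\times R'$. By the fibrewise criterion, $\mathcal W$ is flat over $R'\times\operatorname{Spec}A$. It therefore defines a morphism from $R'\times\operatorname{Spec}A$ to the relative Douady space of $\mathcal X'$, whose image is a single point. All holomorphic functions on $R'\times\operatorname{Spec}A$ come from $A$, so the morphism factors through $\operatorname{Spec}A$. ∎

**Lemma 6.2.** *For every non-empty configuration in $X$ there is a compact connected manifold $M$ with the following property. Each deformation of the configuration over a germ gives a deformation of $M$, compatibly with base change. Over every $A$, this is a bijection on isomorphism classes.*

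*Proof.* A *colouring* $c$ assigns $1$ or $3$ to each point index $a$, and $2$ or $4$ to each submanifold index $b$, so that no incidence receives the pair $(1,4)$. Let $d\ge2$ be the number of colourings. Put $R=S^d$, with one factor for each colouring, and $R_v=\prod_cD_{c(v)}$ for each index $v$.

If $(a,b)$ is an incidence, its two colours are always consecutive. So $R_a\cap R_b$ is one reduced point $r_{ab}$. Any other two distinct indices can be given the colours $(1,3)$, $(2,4)$ or $(1,4)$, with $3$ or $2$ on all remaining indices. The corresponding $R_v$ are therefore disjoint.

In $X_1=X\times R$ consider
$$W_a=\{p_a\}\times R_a,\qquad W_b=Z_b\times R_b.$$
They have dimension and codimension at least $2$. They are pairwise disjoint, except that for each incidence $W_a\cap W_b$ is the reduced point $q_{ab}=(p_a,r_{ab})$.

Let $X_2$ be the blow-up of $X_1$ along all the $W_a$. The strict transform $\widetilde W_b$ is the blow-up of $W_b$ at the points $q_{ab}$, and the $\widetilde W_b$ are disjoint. Let $M$ be the blow-up of $X_2$ along all of them.

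The same construction applies to a deformation of the configuration over any germ. Indeed, for an incidence the intersection of $\mathbf p_a\times R_a$ with $\mathcal Z_b\times R_b$ is the section $(\mathbf p_a,r_{ab})$. So all the centres are smooth over the base, and the construction commutes with base change.

We now invert it over $A$. By Lemmas 2.2 and 6.1, a deformation of $M$ is equivalent to the following data:

* a deformation $\mathcal X'$ of $X$ with sections $\mathbf p_a$;
* for each $b$, a deformation $\mathcal V_b$ of $\widetilde W_b$ in $\mathcal X_2$, the blow-up of $\mathcal X_1=\mathcal X'\times R$ along the subspaces $\mathcal W_a=\mathbf p_a\times R_a$.

We must show that $\mathcal V_b$ is the strict transform of $\mathcal Z_b\times R_b$ for a unique $\mathcal Z_b$ satisfying the incidences.

By Lemma 2.2(a), there is a blow-down $\gamma:\mathcal V_b\to\mathcal W$, where $\mathcal W$ is an abstract deformation of $W_b$ and the centres are sections $\mathbf q_{ab}$. Since $\gamma_*\mathcal O_{\mathcal V_b}=\mathcal O_{\mathcal W}$, the map $\mathcal V_b\to\mathcal X_1$ factors through $\mathcal W$. The resulting map $\mathcal W\to\mathcal X_1$ is a closed embedding, because it is one on the special fibre. By Lemma 6.1, $\mathcal W=\mathcal Z_b\times R_b$.

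Let $(a,b)$ be an incidence. The preimage of $\mathcal W_a$ in $\mathcal V_b$ is locally given by one equation, which is a non-zero-divisor on the special fibre. It is therefore a flat deformation of the exceptional divisor over $q_{ab}$. By (D3) it equals $\gamma^{-1}(\mathbf q_{ab})$. Hence $\mathbf q_{ab}\subset\mathcal W_a$, which means that
$$\mathbf q_{ab}=(\mathbf p_a,r_{ab})\qquad\text{and}\qquad\mathbf p_a\subset\mathcal Z_b.$$
By the universal property of the blow-up, $\mathcal V_b\to\mathcal X_1$ has only one lift to $\mathcal X_2$. So $\mathcal V_b$ is the strict transform of $\mathcal Z_b\times R_b$. The latter is the image of $\mathcal V_b$ in $\mathcal X_1$, which proves uniqueness. ∎

We can now finish the proof of the theorem. Take an exponential germ (1). We may assume that the $P_k$ have rational coefficients. To arrange this, write the coefficients as rational polynomials in one algebraic number $\theta$, replace $\theta$ by a new variable, and add its minimal polynomial as an equation. Since $\theta$ is a simple root, the germ does not change.

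Choose integers $k_\nu$ such that the numbers $a_\nu+k_\nu$ are distinct and non-zero. Then choose a positive integer $m$ such that all $(a_\nu+k_\nu)/m$ have modulus less than $1/10$. Take these $n$ numbers as coordinates $\lambda^\circ_{j(\nu)}$ in the block $B_0$. Fill the three blocks with further numbers from $\mathbb Q(i)$, including $\lambda^\circ_0=0$ and $\lambda^\circ_1=1$, so that all the requirements of Section 3 hold.

Define $\Sigma\subset\Lambda$ by two groups of equations. The first consists of the minimal polynomial over $\mathbb Q$ of $\lambda_j^\circ$, evaluated at $\lambda_j$, for every $j\in N'$ other than the $j(\nu)$. These equations fix those coordinates. The second group is
$$P_k\bigl(m\lambda_{j(1)}-k_1,\dots ,m\lambda_{j(n)}-k_n,\ w_{j(1)}^m,\dots ,w_{j(n)}^m\bigr)=0,\qquad k=1,\dots ,r.$$
If $z_\nu=m\lambda_{j(\nu)}-k_\nu$, then $w_{j(\nu)}^m=e^{2\pi iz_\nu}$. So $\Sigma$ is isomorphic to the germ (1).

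Corollary 5.7 and Lemma 6.2 give a compact connected manifold $M$ and a deformation of it over $\Sigma$ such that $\Sigma(A)\to\operatorname{Def}_M(A)$ is bijective for every $A$. By Lemma 2.1, this is the Kuranishi family of $M$, and it is universal. Theorem 1.1 is proved. ∎
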